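\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}{Problem}
\newcommand{\E}{\mathbb{E}}

\title{Optimal Quantum Lower Bound for Matching Size Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that estimating the maximum matching size of an $n$-vertex bipartite graph of maximum degree $\Delta\ge\operatorname{poly}(1/\varepsilon)$ to within $\varepsilon n$ has quantum query complexity $\Delta^{\Theta(1/\varepsilon)}$. A lower bound of this form was known only for classical algorithms, due to Behnezhad, Roghani, and Rubinstein (FOCS 2023). As a generalization, we prove that the approximate degree of the matching size is $2^{(1/\varepsilon)^{\Omega(1)}}$ already for $\Delta=3$. The same bound follows for two-party communication, and for the product of passes and space in graph streams.
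\end{abstract}

\section{Introduction}

The maximum matching size $\mu(G)$ is one of the most studied parameters in sublinear algorithms \cite{PR07,NO08,YYI09,Beh21}. When the degrees are bounded, it can be approximated with a number of queries that does not depend on the size of the graph.

\begin{problem}[Matching size estimation]
Let $G$ be an unknown bipartite graph with $n$ vertices, known sides, and maximum degree at most $\Delta$. An oracle maps $(v,i)$ to the $i$-th neighbor of $v$, or to $\bot$ if there is none. Output a number $\widehat\mu$ such that
\[
\Pr\bigl[\,|\widehat\mu-\mu(G)|\le\varepsilon n\,\bigr]\ge 2/3.
\]
A quantum algorithm may query the oracle in superposition.
\end{problem}

Yoshida, Yamamoto, and Ito \cite{YYI09} gave an algorithm with $\Delta^{O(1/\varepsilon^2)}$ queries, and it was a well-known open problem whether $\operatorname{poly}(\Delta/\varepsilon)$ queries suffice \cite{Sub}. For classical algorithms the answer is now known. Behnezhad, Roghani, and Rubinstein \cite{BRR23} proved a lower bound of $\Delta^{\Omega(1/\varepsilon)}$ for large enough $\Delta$, and Cohen and Roghani \cite{CR26} recently achieved $\Delta^{O(1/\varepsilon)}$.

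For quantum algorithms the question has remained open: to our knowledge, no lower bound superpolynomial in $\Delta/\varepsilon$ was known. The classical bound does not transfer by general principles. Graph properties in this model can have exponential quantum speedups \cite{BCG+20}, and quantum walks can cross layered graphs in which classical algorithms get lost \cite{CCD+03}. We show that matching size has no such speedup.

\begin{theorem}[Optimal quantum lower bound]\label{thm:query}
Let $\varepsilon>0$ be sufficiently small, $\Delta\ge\varepsilon^{-53}$, and $n\ge\Delta^{1/\varepsilon^2}$. The quantum query complexity of matching size estimation is $\Delta^{\Theta(1/\varepsilon)}$.
\end{theorem}

Our contribution is the lower bound. By \cite{CR26}, it is optimal up to the constant in the exponent. By K\H{o}nig's theorem, it also applies to minimum vertex cover.

\subsection{Generalization: Approximate degree of the matching size}

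Our argument applies to all bounded polynomials. With a smaller exponent, it also applies to subgraphs of a known graph of maximum degree $3$.

\begin{theorem}[Approximate degree]\label{thm:degree}
Let $\varepsilon>0$ be sufficiently small and $n\ge2^{1/\varepsilon}$. There is an $n$-vertex bipartite graph $H$ of maximum degree $3$ with the following property. Every real polynomial in the edge indicators that is within $\varepsilon n$ of $\mu(H')$ for all subgraphs $H'\subseteq H$ has degree at least $2^{(1/\varepsilon)^{c}}$, where $c=1/122$.
\end{theorem}

By the polynomial method \cite{BBC+01}, $2^{(1/\varepsilon)^{\Omega(1)}}$ quantum queries are therefore necessary for every $\Delta\ge3$. For constant $\Delta$, we do not determine the best value of $c$.

\subsection{Implications in communication and graph streaming}

A streaming algorithm sees every edge in each pass, so query lower bounds do not apply to it. After the work of \cite{AKSY20}, Assadi and N \cite{AN21} showed that $(1+\varepsilon)$-approximating the matching size in $n^{o(1)}$ space takes $\Omega(1/\varepsilon)$ passes. This leaves room for an algorithm whose space and number of passes are both $\operatorname{poly}(\log(n),1/\varepsilon)$. Using the pattern matrix method \cite{She11}, we rule this out.

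\begin{theorem}[Communication and streaming]\label{thm:comm}
Let $\varepsilon$, $n$, and $c$ be as in Theorem~\ref{thm:degree}. Suppose that the edges of an $n$-vertex bipartite graph $G$ of maximum degree $3$ are divided between two parties. Estimating $\mu(G)$ to within $\varepsilon n$ with probability $2/3$ takes at least $2^{(1/\varepsilon)^c}$ bits or qubits of communication, for any number of rounds and even with shared entanglement. Hence a $p$-pass streaming algorithm with space $S$ for this task has $pS=\Omega(2^{(1/\varepsilon)^c})$.
\end{theorem}

For example, when $\varepsilon=1/\log_2(n)$, polylogarithmic space forces $2^{(\log n)^{\Omega(1)}}$ passes, compared with the $\Omega(\log n)$ passes given by \cite{AN21}. Their result remains the stronger one when much more space is allowed.

\subsection{Techniques}

We use the polynomial method \cite{NS94,BBC+01} along a one-parameter family of random inputs, as was done for the collision problem \cite{AS04} and for expansion testing \cite{ACL11}. The new part is the family. Readers who want the construction first may go to Section~\ref{sec:construction}.

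\paragraph{The approach of \cite{BRR23}.}
Their hard graph has $k\asymp1/\varepsilon$ levels. A few useful edges join consecutive levels and are hidden among many useless edges. A small set of ``delusive'' vertices misleads an algorithm that tries to follow the useful edges. We keep this level structure. Their analysis follows the subgraph that the algorithm has explored, which has no direct meaning for queries in superposition.

\paragraph{The approach of \cite{Wan26}.}
Our construction resembles Wang's optimal support size tester. A Chebyshev polynomial of degree $D$, as used in \cite{WY19,FPH25}, separates $0$ from values as small as $1/D^2$ times its range. Since the relevant probability weight is unknown, Wang uses a geometric ladder of scales $a_j=2^ja_0$. Each rung has a one-sided test whose slack is tied to its own scale. The tester takes the maximum, so it is enough that one rung responds.

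\paragraph{New strategy for lower bounds.}
We build a similar ladder into the input and let the maximum matching play the role of the tester. For $s\in[0,1]$, the random graph $G_s$ has $k$ levels with scales $a_t=sR^{t-1}$, where $R=\Delta^{\Theta(1)}$. At $s=0$, a large set violates Hall's condition. This violation disappears when the top rung reaches scale $1$, which happens at $s_*=R^{1-k}$. So the matching size separates $0$ from $s_*$, and the $k$ rungs cost only a factor $k$ in accuracy. A single bounded polynomial in $s$ needs degree $R^{\Omega(k)}$ to do the same, because Chebyshev polynomials are extremal.

\paragraph{Step 1: Polynomial dependence on $s$.}
Each vertex has $k$ hidden biased bits, one per level, normalized to have mean $0$ and variance $1$. All moments of such a bit are polynomials in its third moment. We make the third moment at level $t$ affine in $a_t$, and we make the edge rates fixed polynomials in the bits. Expected subgraph counts are then polynomials in $s$.

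\paragraph{Step 2: Slack tied to the scale.}
The edge rates must stay nonnegative on all of $[0,1]$, although consecutive levels have different biases. Adding uniform noise would achieve this, but it would destroy the Hall violation at $s=0$. We instead give level $t$ a slack proportional to $\min\{a_t,1\}$. It vanishes at $s=0$, and it always pays for the mismatch between levels $t$ and $t+1$.

\paragraph{Step 3: Encoding the graph.}
The edges form a Poisson process, and each input bit records whether some set of potential edges is hit. The expectation of every bounded low-degree polynomial in such bits is very close to a low-degree polynomial in $s$. One choice of bits gives adjacency lists. A second choice, based on bit-fixing routes \cite{VB81}, gives subgraphs of a known sparse graph.

\subsection{Related work}

If a multiplicative factor $2$ is allowed in addition to the error $\varepsilon n$, then $\operatorname{poly}(\Delta/\varepsilon)$ classical queries suffice \cite{YYI09,Beh21}. Polynomial quantum improvements for that weaker task are reported in \cite[Section 10.34.1]{Sen26}.

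\section{Preliminaries}

\begin{fact}[Markov brothers' inequality]\label{fact:markov}
If a polynomial $Q$ of degree at most $D$ satisfies $|Q|\le A$ on $[0,1]$, then $|Q'|\le2AD^2$ on $[0,1]$.
\end{fact}

\begin{fact}[\cite{BBC+01}]\label{fact:poly}
Suppose that every oracle answer is computed from $z\in\{0,1\}^M$ by a decision tree of depth at most $h$. Then the probability of each output of a $T$-query quantum algorithm is a polynomial in $z$ of degree at most $2hT$.
\end{fact}

A \emph{$\theta$-bit} has state $1$ with probability $1/(1+e^{2\theta})$ and state $0$ otherwise. Its \emph{value} $\xi$ is $e^\theta$ in state $1$ and $-e^{-\theta}$ in state $0$. Then $\E[\xi]=0$ and $\xi^2=1+2\sinh(\theta)\xi$. Induction on $j$ gives the following.

\begin{fact}\label{fact:bit}
For every integer $j\ge0$, $\E[\xi^j]$ is a polynomial in $\sinh(\theta)$ of degree at most $j$.
\end{fact}

The next three lemmas are standard. They are proved in Appendix~\ref{app}.

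\begin{lemma}\label{lem:moment}
Let $Y_1,\dots,Y_t\in[0,A]$ be independent with means at most $b$. For every integer $r\ge1$, the $L^r$ norm of their average is at most $b+rA/t$.
\end{lemma}

\begin{lemma}\label{lem:paths}
Consider an acyclic directed network with $M$ links and no isolated nodes. Fix a set of left nodes without incoming links and a set of right nodes without outgoing links. For $z\in\{0,1\}^M$, let $F(z)$ be the maximum number of vertex-disjoint left-to-right paths that use only links $e$ with $z_e=1$.

There is a bipartite graph of maximum degree at most $3$ with $O(M)$ vertices and one designated edge per link, such that deleting the designated edges with $z_e=0$ leaves matching size $C+F(z)$. Here $C$ does not depend on $z$.
\end{lemma}

\begin{lemma}[Adapted from \cite{She11}]\label{lem:pattern}
For each $e\in[M]$, let Alice hold $\alpha_e\in\{0,1\}^4$, let Bob hold $(i_e,b_e)\in[4]\times\{0,1\}$, and put $z_e=\alpha_e(i_e)\oplus b_e$. For a protocol with $T\ge1$ qubits of communication and shared entanglement, let $g(z)$ be the average acceptance probability over the inputs that give $z$. For every integer $D\ge0$, some polynomial of degree at most $D$ is within $2^{O(T)-D}$ of $g$ on $\{0,1\}^M$.
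\end{lemma}

\section{The Construction}\label{sec:construction}

Let $k\le R$ be integers. Throughout, $k$ is larger than a suitable absolute constant. The exponents below are chosen to keep the calculations short. Set
\[
\eta=\frac1{10k},\qquad \delta=R^{-2},\qquad \beta=R^{-15},\qquad d=R^{22},\qquad L=R^{25},\qquad s_*=R^{1-k}.
\]
Let $N=2^\ell$ be the least power of two with $N\ge R^{10k^2}$, so that $\ell\le R^3$. Let $q=\lfloor\eta N/4\rfloor$ and $\sigma=q/N$. For $s\in[0,1]$, we define $G_s$ in four steps.

\begin{enumerate}
\item \textbf{The ladder.} Define $\theta_0$ by $1/(1+e^{2\theta_0})=\eta$. For $1\le t\le k$, define $a_t,\theta_t,\theta'_t$ by
\[
a_t=sR^{t-1},\qquad \sinh(\theta_t)=\sinh(\theta_0)+a_t,\qquad \sinh(\theta'_t)=\sinh(\theta_0-\delta)+a_t.
\]

\item \textbf{The types.} Each side has $N$ vertices. The left side is divided, in a fixed way, into $q$ \emph{source} vertices, $q$ isolated vertices, and $N-2q$ \emph{ordinary} vertices. Sources have type $\star$.

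Each ordinary vertex has a $\theta_t$-bit with value $\xi_t$ for every $t\in[k]$. Its type $x\in\{0,1\}^k$ lists the states. Each right vertex has a $\theta'_t$-bit with value $\zeta_t$ for every $t\in[k]$, and its type $y\in\{0,1\}^k$ lists the states. All bits are independent.

\item \textbf{The kernel.} Let $f_{ij}=1+e^{-\delta}\xi_i\zeta_j$. For $1\le t<k$, let
\[
S_t=f_{tt}f_{t+1,t+1},\qquad X_t=f_{t,t+1}f_{t+1,t},\qquad W_t=(1-\beta)S_t+\beta X_t.
\]
Consider the two pairings $(1,2),(3,4),\dots$ and $(2,3),(4,5),\dots$ within $[k]$. For each pairing, multiply $W_t$ over its pairs $(t,t+1)$ and $f_{tt}$ over its unpaired indices $t$. Let $K(x,y)$ be the average of the two products. For sources, let
\[
K(\star,y)=1+e^{\theta_0-\delta}\zeta_1.
\]

\item \textbf{The edges.} Let $K_{uv}$ be the value of $K$ at the types of $u$ and $v$, with $K_{uv}=0$ if $u$ is one of the $q$ isolated vertices. Given the types, independently place $\operatorname{Poi}(dK_{uv}/N)$ edges between each left vertex $u$ and each right vertex $v$.
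\end{enumerate}

Lemma~\ref{lem:kernel} shows that $K\ge0$, so the multigraph $G_s$ is well defined. We write $\E_s$ for expectation at parameter $s$.

\paragraph{Probes.}
Give each edge an independent uniform label from a finite set that does not depend on $s$. A \emph{rectangle} is a set $U\times V$ of left--right pairs with $|U||V|=N$. A \emph{probe} is a fixed set of triples $(u,v,\text{label})$ whose pairs $(u,v)$ all lie in one rectangle. Its bit is $1$ if it contains a labelled edge of $G_s$, and $0$ otherwise.

\section{Correctness}

Write $\mathbf0$ for the all-zero type and $e_t$ for the type whose only $1$ is in position $t$.

\begin{lemma}\label{lem:kernel}
The following hold for all $s\in[0,1]$ and $x,y\in\{0,1\}^k$.
\begin{enumerate}
\item $K(x,y)\ge(1-1/R)\prod_t f_{tt}\ge0$, $K(x,y)\le R^{3k^2}$, and $0\le K(\star,y)\le R^2$.
\item The mean of $K(x,y)$ over either type, with the other type fixed, is $1$. Both $K(x,y)$ and $K(\star,y)$ are polynomials of degree at most $2k$ in the bit values, with coefficients independent of $s$.
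\item If $s=0$, then $K(\star,\mathbf0)=0$, and $K(x,\mathbf0)=0$ for all $x\ne\mathbf0$.
\item If $s=s_*$, then $K(\star,e_1)$, $K(e_t,e_{t+1})$ for $t<k$, and $K(e_k,\mathbf0)$ are at least $\beta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a function of the two states $(x_i,y_j)$, the factor $f_{ij}$ is given by
\begin{align*}
f_{ij}(1,1)&=1+e^{\theta_i+\theta'_j-\delta},& f_{ij}(1,0)&=1-e^{\theta_i-\theta'_j-\delta},\\
f_{ij}(0,0)&=1+e^{-\theta_i-\theta'_j-\delta},& f_{ij}(0,1)&=1-e^{\theta'_j-\theta_i-\delta}.
\end{align*}

\emph{The slack at one level.} Let $\bar a_t=\min\{a_t,1\}$. We have
\[
\theta_t-\theta'_t=\int_{\sinh(\theta_0-\delta)}^{\sinh(\theta_0)}\frac{\mathrm dw}{\sqrt{1+(w+a_t)^2}},
\]
and the integral equals $\delta$ when $a_t=0$. The range of integration lies in $[1,R]$. There $2w/(1+w^2)\ge1/R$, so
\[
1+(w+a_t)^2\ge(1+w^2)(1+\bar a_t/R).
\]
Since $(1+u)^{-1/2}\le1-u/4$ on $[0,1]$, it follows that $0\le\theta_t-\theta'_t\le\delta(1-\bar a_t/(4R))$. Using $1-e^{-u}\ge u/2$ on $[0,1]$, we obtain
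\begin{equation}\label{eq:slack}
f_{tt}(1,0)\ge\frac{\delta\bar a_t}{8R}\ge\frac{\bar a_t}{R^4},\qquad f_{tt}(0,1)\ge\frac\delta2.
\end{equation}
In particular, $f_{tt}\ge0$ and $S_t\ge0$.

\emph{The mismatch between consecutive levels.} Let $i,j\in\{t,t+1\}$. Since $\sinh(\theta_{t+1})\le R\sinh(\theta_t)$, we have $0\le\theta_{t+1}-\theta_t\le\ln(R)$, and likewise for $\theta'$. Hence the exponents in $f_{ij}(1,0)$ and $f_{ij}(0,1)$ are at most $\ln(R)$.

The function $\operatorname{arsinh}$ is increasing and $1$-Lipschitz, so both $\theta_i-\theta_0$ and $\theta'_j-(\theta_0-\delta)$ lie in $[0,Ra_t]$. Their difference is the exponent in $f_{ij}(1,0)$. The inequality $|1-e^w|\le\max\{1,e^w\}\min\{|w|,1\}$ now gives
\begin{equation}\label{eq:mismatch}
|f_{ij}(1,0)|\le R^2\bar a_t,\qquad |f_{ij}(0,1)|\le R.
\end{equation}
The four numbers $f_{ij}(1,1)$ are within a factor $R^2$ of each other, and $1\le f_{ij}(0,0)\le2$. Together with \eqref{eq:slack} and \eqref{eq:mismatch}, this shows that
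\begin{equation}\label{eq:compare}
|f_{ij}(b,b')|\le R^6f_{hh}(b,b')\qquad\text{for all }h,i,j\in\{t,t+1\}\text{ and }b,b'\in\{0,1\}.
\end{equation}

We claim that $X_t\ge-R^{12}S_t$. There are three cases.
\begin{itemize}
\item $x_t=x_{t+1}$ or $y_t=y_{t+1}$. The products $S_t$ and $X_t$ involve the same two state pairs, so \eqref{eq:compare} gives $|X_t|\le R^{12}S_t$.
\item The state pairs of $X_t$ are $(1,1)$ and $(0,0)$. Then $X_t\ge1$.
\item The state pairs of $S_t$ are $(1,1)$ and $(0,0)$. Then $S_t\ge1$, and $|X_t|\le R^3$ by \eqref{eq:mismatch}.
\end{itemize}
Therefore $W_t\ge(1-\beta-\beta R^{12})S_t\ge(1-R^{-2})S_t$. Multiplying over at most $k\le R$ pairs gives the lower bound on $K(x,y)$ in item 1.

\emph{The remaining claims.} Expanding the $W_t$ writes $K(x,y)$ as a convex combination of products $\prod_tf_{t,\tau(t)}$, where $\tau$ is a permutation and the weights do not depend on $s$. The bit values are independent with mean $0$, which gives item 2. They are at most $R^k$ in absolute value, so $K(x,y)\le(1+R^{2k})^k\le R^{3k^2}$. Since $\theta_0-\delta\le\theta'_1\le\theta_0+1$, we also have $0\le K(\star,y)\le1+e^{2\theta_0+1}\le R^2$.

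At $s=0$, every $f_{ij}(1,0)$ vanishes and $\theta'_1=\theta_0-\delta$. This gives item 3.

For item 4, $K(\star,e_1)\ge1$ is immediate. At the types $(e_t,e_{t+1})$, we have $W_t\ge\beta X_t\ge\beta$. The other factors of the same pairing are at least $1$, and the other product is nonnegative. Finally, $a_k=1$ at $s=s_*$, so item 1 and \eqref{eq:slack} give $K(e_k,\mathbf0)\ge R^{-4}/2$.
\end{proof}

The next lemma shows that the matching size separates $0$ from $s_*$.

\begin{lemma}\label{lem:gap}
$\E[\mu(G_{s_*})]-\E[\mu(G_0)]\ge N/(60k)$.
\end{lemma}

\begin{proof}
\emph{The case $s=0$.} Let $U$ consist of the sources and the ordinary vertices of nonzero type. Let $V$ consist of the right vertices of nonzero type. By Lemma~\ref{lem:kernel}, all neighbors of $U$ lie in $V$. Thus $\mu(G_0)\le N-q-|U|+|V|$.

An ordinary vertex has nonzero type with some probability $\pi\le k\eta=1/10$. A right vertex has nonzero type with probability at most $\pi+k\eta(e^{2\delta}-1)\le\pi+\delta$. Hence $\E[|U|-|V|]\ge q-2q\pi-\delta N$, and
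\begin{equation}\label{eq:no}
\E[\mu(G_0)]\le N-q-0.8q+N/R^2.
\end{equation}

\emph{The case $s=s_*$.} We first match the types fractionally. Let $p$ and $p'$ be the type distributions of ordinary and right vertices. Define the left masses $m(x)=(1-2\sigma)p(x)$ and $m(\star)=\sigma$.

Since every $a_t\le1$, all $\theta_t$ and $\theta'_t$ equal $\theta_0+O(k^{-1/2})$. So each bit has state $1$ with probability $(1+O(k^{-1/2}))\eta$. Using $e^{-1/10}>0.9$ and item 1 of Lemma~\ref{lem:kernel}, we get
\begin{equation}\label{eq:masses}
m(e_t),\,p'(e_t)\ge0.85\eta,\qquad p'(\mathbf0)\ge0.85,\qquad K(e_t,e_t)\ge0.9/\eta.
\end{equation}
Start with the matrix $\Pi(x,y)=m(x)p'(y)K(x,y)$ for $x\ne\star$, and $\Pi(\star,y)=0$. Then augment it along the levels: add $\sigma$ to the entries
\[
(\star,e_1),\ (e_1,e_2),\ \dots,\ (e_{k-1},e_k),\ (e_k,\mathbf0),
\]
and subtract $\sigma$ from the entries $(e_t,e_t)$ for $1\le t\le k$.

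By \eqref{eq:masses} and $\sigma\le\eta/4$, all entries stay nonnegative. Every row $x$, including $\star$, sums to $m(x)$. Every column $y\ne\mathbf0$ sums to $(1-2\sigma)p'(y)$, and column $\mathbf0$ sums to $(1-2\sigma)p'(\mathbf0)+\sigma\le p'(\mathbf0)$. At each increased entry we have $m(x)\ge\sigma$, $p'(y)\ge0.85\eta$, and $K(x,y)\ge\beta/2$. Since $1+2/(0.85\eta\beta)\le R^{17}$, every entry satisfies
\[
\Pi(x,y)\le R^{17}m(x)p'(y)K(x,y).
\]

Now give every edge of $G_{s_*}$ between types $x$ and $y$ the weight
\[
\frac{\Pi(x,y)}{d\,m(x)p'(y)K(x,y)}\le R^{-5}.
\]
The \emph{load} of a vertex is the total weight of its edges. Condition on the type of the vertex. By the row and column sums, its expected load is $1$ if it is ordinary or a source, and at most $1$ if it is a right vertex.

The load is a sum of independent terms, one for each vertex on the other side. Given the type of that vertex, the term is a weight times a Poisson variable with mean $\lambda=dK/N\le1$, whose second moment is at most $2\lambda$. So the conditional variance of the load is at most $2R^{-5}$. Its expected excess over $1$ is therefore at most $R^{-2}$.

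Lowering weights to remove each excess gives a fractional matching. In a bipartite graph, its total weight is at most the maximum matching size. Hence
\[
\E[\mu(G_{s_*})]\ge N-q-2N/R^2.
\]
By \eqref{eq:no}, the gap is at least $0.8q-3N/R^2\ge N/(60k)$.
\end{proof}

In contrast, bounded polynomials of low degree do not separate $0$ from $s_*$.

\begin{lemma}\label{lem:blind}
\begin{enumerate}
\item For every $s$ and every rectangle, the expected number of ordered pairs of distinct edges of $G_s$ in the rectangle is at most $L^2$.
\item Let $z\in\{0,1\}^M$ be the bits of $M\le N^2$ probes. If a polynomial $P$ has degree at most $R^{k/4}$ and $|P|\le2$ on $\{0,1\}^M$, then
\[
\bigl|\E_{s_*}[P(z)]-\E_0[P(z)]\bigr|\le R^{-k/3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given the types, the number of edges in a rectangle $U\times V$ is Poisson with mean
\[
\Lambda=\frac d{|U||V|}\sum_{u\in U,\,v\in V}K_{uv}.
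\]
One of $U,V$ has size at least $\sqrt N\ge R^{5k^2}$. Fix a vertex in the other set and condition on its type. By Lemma~\ref{lem:kernel}, its terms $K_{uv}$ are independent, lie in $[0,R^{3k^2}]$, and have means at most $R^2$. Lemma~\ref{lem:moment} and the triangle inequality give
\begin{equation}\label{eq:load}
\|\Lambda\|_r\le d(R^2+1)\le L\qquad\text{for all integers }1\le r\le R^{2k^2}.
\end{equation}
The expectation in item 1 is $\E_s[\Lambda^2]$, so item 1 follows.

For item 2, let $D=\lfloor R^{k/4}\rfloor$. On $\{0,1\}^M$, write
\[
P(z)=\sum_{A\subseteq[M],\,|A|\le D}c_A\prod_{e\in A}(1-z_e).
\]
M\"obius inversion gives $|c_A|\le2^{D+1}$, so $\sum_A|c_A|\le2(2M+2)^D\le e^{3\ell D}$.

Let $w_A(u,v)$ be the fraction of labels for which $(u,v,\text{label})$ lies in some probe of $A$. Then
\[
\E_s\Bigl[\prod_{e\in A}(1-z_e)\Bigr]=\E_s\bigl[e^{-\Lambda_A}\bigr],\qquad\text{where}\quad\Lambda_A=\frac dN\sum_{u,v}w_A(u,v)K_{uv}\ge0.
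\]
Put $r=8DL\le R^{2k^2}$. The support of $w_A$ is covered by at most $D$ rectangles, so \eqref{eq:load} gives $\|\Lambda_A\|_r\le DL$. By Taylor's theorem,
\[
\Bigl|\E_s\bigl[e^{-\Lambda_A}\bigr]-\sum_{j<r}\frac{(-1)^j\E_s[\Lambda_A^j]}{j!}\Bigr|\le\frac{\E_s[\Lambda_A^r]}{r!}\le\Bigl(\frac{eDL}{r}\Bigr)^r\le e^{-r}.
\]

By Lemma~\ref{lem:kernel}, $\Lambda_A^j$ is a polynomial of degree at most $2kj$ in the independent bit values, with coefficients independent of $s$. All $\sinh(\theta_t)$ and $\sinh(\theta'_t)$ are affine in $s$. By Fact~\ref{fact:bit}, $\E_s[\Lambda_A^j]$ is thus a polynomial in $s$ of degree at most $2kj$.

Summing over $A$, we obtain a polynomial $Q$ of degree at most $2kr\le16R^{26+k/4}$ with
\[
|\E_s[P(z)]-Q(s)|\le e^{3\ell D-r}\le e^{-L}\qquad\text{for all }s\in[0,1].
\]
In particular, $|Q|\le3$ on $[0,1]$. Fact~\ref{fact:markov} gives
\[
\bigl|\E_{s_*}[P(z)]-\E_0[P(z)]\bigr|\le2e^{-L}+6\bigl(16R^{26+k/4}\bigr)^2R^{1-k}=2e^{-L}+1536R^{53-k/2}\le R^{-k/3}.\qedhere
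\]
\end{proof}

For Theorems~\ref{thm:degree} and~\ref{thm:comm}, we encode $G_s$ inside a known network.

\begin{lemma}\label{lem:network}
Let $R=k$. There is a network as in Lemma~\ref{lem:paths} with $M\le2k^{119}N$ links and $0\le F\le N$, such that no polynomial of degree at most $k^{k/4}$ is within $4/k^2$ of $F/N$ on all of $\{0,1\}^M$.
\end{lemma}

\begin{proof}
Let $B=k^{58}$, and identify each side of $G_s$ with $\{0,1\}^\ell$. The network has stages $0,\dots,\ell$. Stages $0$ and $\ell$ are the left and right sides. Every other stage consists of \emph{interior} nodes $(w,b)$, with a word $w\in\{0,1\}^\ell$ and a slot $b\in[B]$. A link joins a node of stage $i-1$ to a node of stage $i$ whenever their words agree outside position $i$. Thus $M\le2\ell NB^2\le2k^{119}N\le N^2$.

The label of an edge $(u,v)$ is a sequence of $\ell-1$ slots. Its \emph{route} visits the word $(v_1,\dots,v_i,u_{i+1},\dots,u_\ell)$ at stage $i$, in the slot given by its label. Set $z_e=1$ if link $e$ lies on the route of some edge of $G_s$. The pairs $(u,v)$ that visit a given word at stage $i$ form a rectangle with sides $2^i$ and $2^{\ell-i}$. So each $z_e$ is the bit of a probe.

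Call an edge \emph{bad} if its route shares an interior node with the route of another edge. By item 1 of Lemma~\ref{lem:blind}, the expected number of bad edges is at most $\ell NL^2/B$. Delete the bad edges and all links on their routes. Each bad edge decreases $\mu$ by at most $1$ and $F$ by at most $\ell$. The remaining links form a subdivision of the remaining multigraph, so the two quantities are now equal. Hence, for every $s$,
\[
\E_s\bigl[|F(z)-\mu(G_s)|\bigr]\le\ell^2NL^2/B\le N/k^2.
\]
If $P$ is within $4/k^2$ of $F/N$, then $|P|\le2$, and Lemma~\ref{lem:gap} gives
\[
\E_{s_*}[P(z)]-\E_0[P(z)]\ge\frac1{60k}-\frac{10}{k^2}>k^{-k/3}.
\]
By item 2 of Lemma~\ref{lem:blind}, $P$ has degree greater than $k^{k/4}$.
\end{proof}

The three proofs below use the same \emph{padding}. Given a graph on $n_0\le n$ vertices, take $\lfloor n/n_0\rfloor$ identical disjoint copies and add isolated vertices to reach $n$ vertices. An estimate with error $\varepsilon n$ for the padded graph gives an estimate with error at most $2\varepsilon n_0$ for the original graph.

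\begin{proof}[Proof of Theorem~\ref{thm:query}]
The upper bound is the classical $\Delta^{O(1/\varepsilon)}$-query estimator for bipartite graphs in \cite{CR26}. For the lower bound, take
\[
k=\Bigl\lfloor\frac1{1000\varepsilon}\Bigr\rfloor,\qquad R=\lfloor\Delta^{1/53}\rfloor,\qquad B=R^{53}.
\]
Then $k\le R$, $B\le\Delta$, and $2N\le4R^{10k^2}\le n$.

Give each vertex $B$ \emph{ports}, and name all ports by distinct strings of $2\ell$ bits. The label of an edge chooses one port at each endpoint. For each port, each position $j\in[2\ell]$, and each $b\in\{0,1\}$, define a probe. It consists of the labelled pairs that use this port and whose other port has bit $b$ in position $j$. This probe lies in the rectangle formed by one vertex and the whole opposite side. There are $M=8\ell BN\le N^2$ probes.

For an arbitrary $z\in\{0,1\}^M$, say that a port \emph{points to} a port on the opposite side if its probes with bit $1$ are exactly those $(j,b)$ that agree with the name of the latter. Let $H(z)$ be the simple graph in which two vertices are adjacent if they have ports that point to each other. It is bipartite and has maximum degree at most $B$. The sorted adjacency list of a vertex is computed by a decision tree of depth $8\ell B$, which reads the probes of its ports and of the ports that they point to.

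When $z$ comes from $G_s$, the graph $H(z)$ is a subgraph of $G_s$. It contains every edge that shares no port with another edge. Item 1 of Lemma~\ref{lem:blind}, applied at each of the $2N$ vertices, gives
\begin{equation}\label{eq:ports}
0\le\E_s[\mu(G_s)-\mu(H(z))]\le2NL^2/B=2N/R^3.
\end{equation}

Suppose that a quantum algorithm solves the problem with $T$ queries. Run it on the padding of $H(z)$, and take the median of $O(\log k)$ runs so that the failure probability is at most $1/(1000k)$. Clip the resulting estimate of $\mu(H(z))$ to $[0,N]$, divide it by $N$, and let $P(z)$ be its expectation. For every $z\in\{0,1\}^M$, we have $0\le P(z)\le1$ and
\[
\Bigl|P(z)-\frac{\mu(H(z))}N\Bigr|\le4\varepsilon+\frac1{1000k}\le\frac1{200k}.
\]
By Fact~\ref{fact:poly}, $P$ is a polynomial of degree $O(\ell BT\log k)$, which is at most $R^{57}T$. Lemma~\ref{lem:gap} and \eqref{eq:ports} give
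\[
\E_{s_*}[P(z)]-\E_0[P(z)]\ge\frac1{60k}-\frac2{R^3}-\frac1{100k}>R^{-k/3}.
\]
By item 2 of Lemma~\ref{lem:blind}, $T>R^{k/4-57}=\Delta^{\Omega(1/\varepsilon)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Take $R=k=\lfloor\varepsilon^{-1/122}\rfloor$, and apply Lemma~\ref{lem:paths} to the network of Lemma~\ref{lem:network}. The resulting graph has $n_0=O(M)\le k^{120}N\le2^{1/\varepsilon}$ vertices. Let $H$ be its padding.

In a polynomial that approximates the matching size on subgraphs of $H$, substitute $z_e$ for every copy of the designated edge of link $e$, and $1$ for all other edges. After an affine rescaling, the result is within $2\varepsilon n_0/N\le2/k^2$ of $F/N$. By Lemma~\ref{lem:network}, its degree exceeds $k^{k/4}\ge2^{k+1}\ge2^{(1/\varepsilon)^c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Use the same $k$ and the same network, and give the parties inputs as in Lemma~\ref{lem:pattern}. Replace each link $e$ by eight paths of length two, indexed by $(i,b)\in[4]\times\{0,1\}$. Alice keeps the first link of path $(i,b)$ if $\alpha_e(i)\oplus b=1$. Bob keeps its second link if $(i,b)=(i_e,b_e)$. Exactly one of these paths survives if $z_e=1$, and none survives otherwise. So the maximum number of disjoint left-to-right paths is $F(z)$.

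Apply Lemma~\ref{lem:paths} to this network, give the undesignated edges to Alice, and pad. Before padding, the graph again has $O(M)\le k^{120}N$ vertices. A protocol with $T$ qubits therefore estimates $F(z)/N$ to within $2/k^2$.

Take the median of $O(\log k)$ runs, clip it to $[0,1]$, and accept with that probability. On every input, the acceptance probability is within $3/k^2$ of $F(z)/N$. Let $D=\lfloor k^{k/4}\rfloor$. By Lemma~\ref{lem:pattern}, some polynomial of degree at most $D$ is within $3/k^2+2^{O(T\log k)-D}$ of $F/N$. Lemma~\ref{lem:network} then forces $T=\Omega(D/\log k)$, so $T\ge2^{k+1}\ge2^{(1/\varepsilon)^c}$.

Finally, a $p$-pass streaming algorithm with space $S$ gives a protocol with $O(pS)$ bits, by placing Alice's edges before Bob's in the stream.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:moment}, \ref{lem:paths}, and \ref{lem:pattern}}\label{app}

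\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Expand $\E[(\sum_iY_i)^r]$ over sequences of $r$ indices. In each term, bound every repeated occurrence of a variable by $A$. By independence, every first occurrence then contributes at most $b$. At each position there are at most $t$ new indices and at most $r$ repeated ones. So the expectation is at most $(tb+rA)^r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Attach the incoming links of each node to it through a binary tree of permanent links, and do the same for its outgoing links. This preserves $F$, makes all in-degrees and out-degrees at most $2$, and leaves $O(M)$ nodes.

Replace each left node $w$ by a vertex $w^+$ and each right node $w$ by a vertex $w^-$. Replace each of the $C$ other nodes $w$ by two vertices $w^-,w^+$ joined by an edge. Replace each link $w\to w'$ by an edge between $w^+$ and $(w')^-$. The result is bipartite with maximum degree at most $3$.

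The $C$ edges $w^-w^+$ form a matching whose augmenting paths correspond exactly to the left-to-right paths. The maximum matching size exceeds the size of any given matching by the maximum number of vertex-disjoint augmenting paths. So it equals $C+F(z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pattern}]
Let $Z$ be the number of input pairs, and let $\mathbf A$ be the matrix of acceptance probabilities. For $\varphi\colon\{0,1\}^M\to\mathbb R$, let $\mathbf\Phi$ be the matrix whose entry at an input pair is $\varphi(z)$. Write $\widehat\varphi(S)=2^{-M}\sum_z\varphi(z)(-1)^{\sum_{e\in S}z_e}$. We use two known facts:
\[
\|\mathbf A\|_{\mathrm{tr}}\le2^{O(T)}\sqrt Z,\qquad \|\mathbf\Phi\|_{\mathrm{op}}=\sqrt Z\,\max_{S\subseteq[M]}|\widehat\varphi(S)|\,2^{-|S|}.
\]
The first is the trace norm bound for protocols with entanglement \cite{LS09}. The second is the spectrum of a pattern matrix with blocks of size $4$ \cite[Theorem 4.3]{She11}.

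By linear programming duality, the uniform distance from $g$ to the polynomials of degree at most $D$ is the maximum of $\sum_z\varphi(z)g(z)$ over all $\varphi$ with $\sum_z|\varphi(z)|\le1$ and $\widehat\varphi(S)=0$ for $|S|\le D$. Such a $\varphi$ has $|\widehat\varphi(S)|\le2^{-M}$ for all $S$. Each $z$ arises from exactly $Z/2^M$ input pairs, so
\[
\sum_z\varphi(z)g(z)=\frac{2^M}Z\langle\mathbf A,\mathbf\Phi\rangle\le\frac{2^M}Z\|\mathbf A\|_{\mathrm{tr}}\|\mathbf\Phi\|_{\mathrm{op}}\le2^{O(T)-D}.\qedhere
\]
\end{proof}

\end{document}
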